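\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\def\Proof{\noindent{\bf Proof }}
\def\qed{\hfill$\square$\medskip}
\def\PP{\mathcal P}
\def\UU{\mathcal U}
\def\dv{\operatorname{div}}
\begin{document}

\title{The $L^2$ modulus of local time as a Hamiltonian:\\ collapse of the self-avoiding walk on $Z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give each self-avoiding walk on $Z^3$ with $n$ sites the weight $e^{-\beta H}$, where $H=\sum_{x\sim y}(\ell^x-\ell^y)^2$ is the lattice $L^2$ modulus of continuity of its local time. This is the interacting self-avoiding walk, the standard model of a polymer in a poor solvent. We show that it collapses for all sufficiently large $\beta$. Its diameter is of order $n^{1/3}$, and its partition function satisfies
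\[ e^{fn-Cn^{2/3}}\le Z_n\le e^{fn-cn^{2/3}} \]
for a constant $f$ and constants $0<c<C$.
\end{abstract}

\footnotetext{Key words and phrases: local time, interacting self-avoiding walk, collapse, surface tension. AMS subject classification: 60K35, 82B41, 82D60.}

\section{Introduction}

In \cite{MR} Marcus and Rosen obtain a central limit theorem for $\int(L^{x+h}_t-L^x_t)^2\,dx$, where $L$ is the local time of a L\'evy process. The reason for studying this quantity is given in \cite{CLMR}: its lattice version is the Hamiltonian of a polymer in a repulsive medium. A central limit theorem describes the Hamiltonian under the law of the free process. The main question about the polymer is whether the Hamiltonian makes it collapse to a globule. In this paper we answer that question for the self-avoiding chain in three dimensions.

Let $\omega=(\omega_0,\ldots,\omega_{n-1})$ be a nearest neighbor self-avoiding walk on $Z^3$ with $\omega_0=0$, and let $\ell^x=\sum_i1_{\{\omega_i=x\}}$. Set
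\begin{equation}
H(\omega)=\sum_{x\sim y}(\ell^x-\ell^y)^2,\qquad Z_n=\sum_\omega e^{-\beta H(\omega)},\qquad Q_n(\omega)=\frac{e^{-\beta H(\omega)}}{Z_n},
\end{equation}
where the first sum is over the edges of $Z^3$. Thus $H$ counts the edges that leave the range of $\omega$. If $\omega$ has $m$ contacts, that is, pairs of neighboring sites that are not consecutive, then $H=4n+2-2m$. Therefore $Q_n$ is the interacting self-avoiding walk with reward $e^{2\beta}$ per contact.

\begin{theorem}\label{t1}
There is a $\beta_0<\infty$ such that for each $\beta\ge\beta_0$ there are constants $f$ and $0<c<C<\infty$ for which
\begin{equation}\label{main}
e^{fn-Cn^{2/3}}\le Z_n\le e^{fn-cn^{2/3}}
\end{equation}
for all sufficiently large $n$.
\end{theorem}

\begin{theorem}\label{t2}
For each $\beta\ge\beta_0$ there is a $C<\infty$ such that, for all sufficiently large $n$,
\begin{equation}
Q_n\big(\max_i|\omega_i|>Cn^{1/3}\big)\le e^{-n^{1/3}}.
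\end{equation}
\end{theorem}

Any $n$ distinct sites have radius of gyration at least $cn^{1/3}$. Consequently the $p$-th moments of the diameter and of the radius of gyration are of exact order $n^{p/3}$, for every $p>0$. When $\beta=0$, submultiplicativity gives $Z_n\ge e^{f(n-1)}$, so that (\ref{main}) fails. In this sense the model has a phase transition.

The form (\ref{main}) was predicted by Owczarek, Prellberg and Brak \cite{OPB}. Collapse has been proved in the plane for partially directed walks, see \cite{CNP}, and for prudent walks \cite{PT}. For walks that may intersect themselves, van der Hofstad and Klenke \cite{HK} obtain the lower bound $n^{1/d}$ on the size when repulsion dominates, and the critical case in dimension one is treated in \cite{HKK}. Weak attraction is known not to cause collapse in related models in dimensions $d\ge4$; see \cite{BSW,HH}. We know of no earlier proof of collapse for a self-avoiding walk in three dimensions. We do not estimate $\beta_0$, identify the constant in the surface term, or bound the end-to-end distance from below.

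A comparison of energies does not prove these theorems. A globule has entropy proportional to its volume, and one must show that no shape gains enough entropy to pay for a larger surface. We do this by filling the outside of a globule with a sample of the optimal dense phase, and sewing the two together. The result cannot be better than optimal, so what the sewing gains bounds the weight of the globule.

The difficulty is that $Z^3$ is bipartite. A dense system of paths carries a conserved flux, and a mismatch of fluxes can only be absorbed by vacant sites. The natural bound on the mean cost of these sites is \emph{exactly} the energy of the surface that is removed. We show that the bound is not attained unless nearly all the sites on the surface have the same parity. In that case it pays to cut the globule below its surface instead, or else the globule is short of entropy there.

The use of a flux to patch configurations has an analogue for dimers on $Z^3$ in the work of Chandgotia, Sheffield and Wolfram \cite{CSW}. Here we must also keep the chain in one piece. The induction on contours in Section 4 is in the spirit of Pirogov--Sinai theory, \cite[Chapter 7]{FV}.

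The critical ingredient in the proofs is Lemma \ref{key}, which is proved in Section 3. It uses Lemmas \ref{rep}--\ref{fill}, which are stated in Section 2. Theorems \ref{t1} and \ref{t2} are proved in Sections 4 and 5. Lemmas \ref{ent}--\ref{fill} are proved in Section 6, and Lemma \ref{rep} in Section 7, which is an appendix.

\section{Estimates for systems of paths}

A \emph{configuration} $\eta$ is a set of edges, called \emph{links}, with at most two links at each site. A site is \emph{occupied} if it has a link and \emph{vacant} otherwise. An \emph{end} is a site with one link. A \emph{polygon} is a configuration that consists of one cycle. A configuration is \emph{regular} if it has no ends and no finite cycles. A configuration on a set of sites $\Lambda$ specifies the links at each site of $\Lambda$, so there are at most $22^{|\Lambda|}$ of them.

Let $A$ be the set of occupied sites. A \emph{boundary edge} has exactly one endpoint in $A$, and $N(\Lambda)$ is the number of boundary edges within $\Lambda$. For a number $f$, chosen in Section 3, set
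\begin{equation}
w_\Lambda(\eta)=\exp\{-f|A\cap\Lambda|-\beta N(\Lambda)\}.
\end{equation}

Two points are $*$-adjacent if their sup-distance is one. We use two standard facts. The first is the isoperimetric inequality $N(Q)\ge c\min(|A\cap Q|,|Q\setminus A|)^{2/3}$ for cubes $Q$. The second is due to Kesten; see \cite{T}.
\begin{itemize}
\item[(K)] If $X$ is $*$-connected, and finite or cofinite, and $X'$ is a connected component of $X^c$, then the points of $X'$ that are $*$-adjacent to $X$ form a connected set.
\end{itemize}
Constants $c,C$ are absolute unless we say otherwise.

A \emph{switch} is a pair of links that are opposite sides of a unit square. To \emph{flip} it is to replace them by the other two sides. We only use families of switches whose squares can be flipped when needed; a flip is made only if the two links would otherwise lie on different paths or cycles.

\begin{lemma}\label{rep}
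Let $\eta$ be a finite configuration with a family of switches that have no common sites, and let $W\ne\emptyset$ be a finite set of sites that contains all ends. Suppose that the links, the edges within $W$ and the squares of the switches form a connected graph. If every component of $W$ contains an even number of ends, then by flipping switches and changing $\eta$ within distance $C$ of $W$ one can obtain a polygon. If exactly two components contain an odd number, one can obtain a polygon or a self-avoiding walk.
\end{lemma}

Let $\pi(x)=1$ if $x_1+x_2+x_3$ is even and $\pi(x)=-1$ otherwise. Let $\mathbf j$ be the vector measure obtained by sending a unit current along each link, from its even to its odd endpoint. The \emph{flux} through a square is the net current that crosses it. Let
\begin{equation}
\PP=\{J\in R^3:\ |J|_\infty\le1/2,\ |J|_1\le1\}.
\end{equation}
For a cube $p$ of even side let $\bar J(p)$ be $|p|^{-1}$ times the sum of the directions of the links that leave even sites of $p$. Then $\bar J(p)\in\PP$. We call $p$ \emph{extremal} if $|\bar J(p)|_1>1-2c_0$.

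The number of regular configurations that occupy all of a cube of side $k$ is $\exp\{(h_*+o(1))k^3\}$ for some $h_*$, by subadditivity.

\begin{lemma}\label{ent}
We have $h_*\ge\frac14\log3$, and there are $c_0,c_1>0$ with the following property. Let $\epsilon>0$, let $k$ be even and sufficiently large, and then let $\beta$ be sufficiently large. If $f\ge h_*$ and $p$ is a cube of side $k$, then
\begin{equation}\label{loc}
\sum\exp\big\{-f|A\cap p|-\sqrt\beta N(p)+c_1k^31_{\{p\text{ extremal}\}}\big\}\le e^{\epsilon k^3},
\end{equation}
where the sum is over the regular configurations on $p$.
\end{lemma}

Suppose that $\Lambda$ is a disjoint union of cubes of side at least $\beta$. Tiling it by cubes of side $k$ we see that
\begin{equation}\label{crude}
\sum w_\Lambda\,e^{\beta N(\Lambda)/2}\le e^{o(1)|\Lambda|}\qquad\text{as }\beta\to\infty,
\end{equation}
where the sum is over configurations with no cycles and at most two ends.

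Let $\phi$ be the convolution of the indicator of $[-\frac12,\frac12]^3$ with a smooth radial probability density supported in the ball of radius $\frac12$. For even $s$ let $\phi_s=s^{-3}\phi(\cdot/s)$. Then $\sum_x\phi_s(z-x)=1$ and $\sum_x\pi(x)\phi_s(z-x)=0$. Set
\begin{equation}
J=J_s=\phi_s*\mathbf j,\qquad\chi(z)=\sum_{x\in A}\phi_s(z-x),\qquad\nu_\pm(z)=\sum_{\pi(x_e)=\pm1}\phi_s(z-x_e).
\end{equation}
The last sum is over boundary edges $e$, and $x_e$ is the occupied endpoint of $e$. Let $\nu=\nu_++\nu_-$ and $\nu_0=\min(\nu_+,\nu_-)$.

\begin{lemma}\label{div}
Suppose that there are no ends in $Q=z+[-2s,2s]^3$. Then $J(z)$ is within $C/s$ of $\chi(z)\PP$. Let $J'\in\PP$ be a random vector whose law is invariant under the symmetries of the cube, with $P(|J'|_1\le1-c_0)\ge\frac12$. Then at $z$, up to errors $O(s^{-4}N(Q))$,
\begin{gather}
3E\,|\dv J-J'\cdot\nabla\chi|\le\nu-c_0\nu_0,\qquad 3|\dv J|\le\nu,\label{d1}\\
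3|\nabla\chi|_\infty\le\nu+6\nu_0.\label{d2}
\end{gather}
\end{lemma}

The next lemma realizes a vector field by paths, at a cost of three boundary edges per unit of divergence. It is essential that this is the same constant as in (\ref{d1}).

Let $r$ and $\lambda$ be even integers, let $s=\lambda^2r$, and let $t$ be a multiple of $s$. Let $Y$ be a finite union of cubes of a grid of side $t$, and prescribe the links that cross its boundary $\partial Y$. Let $F:Y\to R^3$ be within $C/s$ of $\PP$ and satisfy $|\nabla F|\le C/s$ in each cube. The \emph{mismatch} $\Delta$ is the sum of two terms. The first is the integral of the absolute jump of $F$ over the faces inside $Y$. The second is the sum, over the squares of side $r$ that tile $\partial Y$, of the absolute difference between the prescribed flux and the flux of $F$.

\begin{lemma}\label{fill}
Let $\epsilon'>0$, let $\lambda$ be sufficiently large, and let $r$ be sufficiently large in terms of $\epsilon'$, $\lambda$ and $t/s$. There exist a configuration on $Y$ with the prescribed boundary links, a family of switches with no common sites, and a set $W$ that contains all ends in $Y$, such that:
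\begin{enumerate}
\item $|W|\le\epsilon'|Y|/t$. The part of $W$ belonging to a $*$-component of $Y$ is connected, and every link in that component is joined to it through links and switches.
\item The number of edges from a vacant site of $Y$ to a site that is occupied, or is outside $Y$, is at most
\begin{equation}
3\int_Y|\dv F|+3\Delta+\epsilon'|Y|/t,
\end{equation}
where the divergence is taken within the cubes.
\end{enumerate}
\end{lemma}

\section{Removing the surface of a globule}

We use constants
\begin{equation}\label{order}
B,\ \delta,\ K',\ a,\ K,\ \epsilon,\ k,\ \kappa,\ \gamma,\ \epsilon',\ \lambda,\ \sigma_0,\ K'',\ \beta,
\end{equation}
which are chosen in this order. The constants $\delta,a,\epsilon,\kappa,\gamma,\epsilon'$ are small, and the others large, in terms of their predecessors. A \emph{cell} is a cube of the grid of side $k$.

Let $\mathcal M$ be the set of laws of regular configurations on $Z^3$ that are invariant under all automorphisms of the lattice and have density $d(\mu)\ge1-\gamma$. Let $h(\mu)$ be the entropy and $e(\mu)$ the mean number of boundary edges, both per site. Define
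\begin{equation}
f=\max_{\mu\in\mathcal M}\frac{h(\mu)-\beta e(\mu)}{d(\mu)},\qquad\Phi(\mu)=h(\mu)-fd(\mu)-\beta e(\mu).
\end{equation}
The maximum exists because $\mathcal M$ is compact and $h$ is upper semicontinuous. From now on $\mu$ is a maximizer. Thus $\Phi(\mu)=0$, and $\Phi\le0$ on $\mathcal M$. By the variational principle some fully occupied law has entropy $h_*$, so $h_*\le f\le C$.

The marginal of $\mu$ on any finite set $\Lambda$ has entropy at least $|\Lambda|h(\mu)$, by the chain rule. Hence (\ref{loc}) and Jensen's inequality give
\[ (\beta-\sqrt\beta)E_\mu N(p)+c_1k^3\mu(p\text{ is extremal})\le\epsilon k^3. \]
This also holds with smaller $\epsilon$ and larger cubes, if $\beta$ is large. Therefore
\begin{equation}\label{bulk}
\mu(\text{a given cell is extremal})\le\epsilon/c_1,\qquad\lim_{\beta\to\infty}\beta e(\mu)=0.
\end{equation}

Let $R$ be $K\beta$, rounded to a multiple of $20k$. A \emph{block} is a cube $Q$ of the grid of side $R$, and $Q'$ is the concentric cube of side $6R/5$. We call $Q$ \emph{thin}, \emph{mixed} or \emph{full} according as the occupied fraction of $Q'$ is less than $a$, in $[a,1-a]$, or greater than $1-a$. A thin block is never $*$-adjacent to a full one. If $V$ is a set of blocks, $|V|$ is their number and $V^+$ is the set of sites within sup-distance $R/2$ of them.

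Fix two sites $u,v$; all bounds are uniform in them. Let $V$ be a finite $*$-connected set of blocks, and let $M\subseteq V$ contain every block of $V$ that is $*$-adjacent to $V^c$. Consider the self-avoiding walks from $u$ to $v$ for which the blocks of $M$ are mixed, and the other blocks $*$-adjacent to $M$ are full if they are in $V$ and thin if they are not. Let $\Omega(V,M)$ be the set of their restrictions to $V^+$. Set
\[ Z(V,M)=\sum_{\Omega(V,M)}w_{V^+}, \]
and let $P_{V,M}$ be the corresponding probability.

\begin{lemma}\label{key}
There is a $\tau>0$, depending only on the constants up to $a$ in (\ref{order}), with the following property. If $|V|\ge K''|M|$ and the mean vacant fraction of $V$ under $P_{V,M}$ is at most $\gamma/2$, then
\begin{equation}\label{Z}
Z(V,M)\le\exp\{-\tau\beta R^2|M|\}.
\end{equation}
\end{lemma}

\Proof Fix an element of $\Omega(V,M)$ and a walk $\omega$ that extends it. The symbols $A,N,J,\chi,\nu$ refer to $\omega$. Let $\eta'$ have law $\mu$, and let $J'$ be its smoothed current. We combine $\omega$ and $\eta'$ into one configuration. We call a quantity \emph{negligible} if its mean can be made smaller than any given multiple of $R^2|M|$ by the choice of the constants after $K$ in (\ref{order}).

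Let $M_y$ be the set of sites within sup-distance $y$ of $M$. Until the end of Subsection 3.3 we assume that
\begin{equation}\label{few}
N(M_{R/3})\le BR^2|M|.
\end{equation}

\subsection{Balanced cubes}

Call a cube \emph{balanced} if its occupied fraction is in $[\frac1{32},\frac{31}{32}]$. If its side is $l$, it contains at least $cl^2$ boundary edges. We first find disjoint balanced cubes in $M_{R/10}$, with sides $l_i\ge K'\beta$, such that
\begin{equation}\label{bal}
\sum_il_i^2\ge ca^{2/3}R^2|M|.
\end{equation}

By (\ref{few}) there are $c|M|$ blocks $Q\in M$ for which the $Q'$ are disjoint and $N(Q')\le CBR^2$. In such a $Q'$ the minority, occupied or vacant, has at least $aR^3$ sites. Each of them lies in a balanced subcube. Indeed, if $Q'$ is not balanced, take nested cubes from the site to $Q'$ whose sides at most double, and use the last one in which the minority has fraction at least $\frac1{32}$. The Vitali covering lemma gives disjoint balanced subcubes of total volume at least $caR^3$. Those with side less than $K'\beta$ have total volume at most $CK'\beta N(Q')\le CK'BR^3/K$, and we drop them. Since $\sum l_i^2\ge(\sum l_i^3)^{2/3}$ in each $Q'$, we get (\ref{bal}).

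We say that one of these cubes, of side $l$, is \emph{erased} if it has more than $Bl^2$ boundary edges, or if its extremal cells have volume more than $\delta^3\rho_0^3l^3$. Otherwise it is \emph{flat}. Here $\rho_0=\rho_0(B,\delta)>0$ is such that every flat cube contains a ball, with center $x_0$ and radius $\rho\ge\rho_0l$, in which $A$ differs from a half-space $\{(x-x_0)\cdot\xi<0\}$, $|\xi|=1$, in volume less than $\delta^3\rho^3$.

To see that $\rho_0$ exists, identify sites with unit cubes and rescale. The subsets of $[0,1]^3$ with volume in $[\frac1{32},\frac{31}{32}]$ and relative perimeter at most $B$ form a compact set in $L^1$. Each has such a ball, because by De Giorgi's theorem its blow-ups at a point of the reduced boundary converge to a half-space, \cite[Chapters 12 and 15]{Ma}. The same ball serves for all nearby sets.

In a flat cube let $D$ be the cylinder with center $x_0$, axis $\xi$, radius $\rho/2$ and half-height $\delta\rho$. Let $S$ be the area of its base.

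\subsection{The new configuration}

Let $\sigma_i=\lambda^{3i}\sigma_0$, $i_0=\lceil1/\epsilon'^2\rceil$ and $t=\sigma_{i_0+1}$. Call a site $x$ \emph{rough} if $N(x+[-3t,3t]^3)\ge\kappa t^2$. Otherwise the minority in this cube has at most $C\kappa^{3/2}t^3$ sites, and we call $x$ \emph{inner} if the majority is occupied and \emph{outer} if it is vacant. There are at most $Ct/\kappa$ rough sites per boundary edge. Note that $t$ does not depend on $\beta$.

By averaging, choose $y\in[R/8,R/4]$ so that within distance $10t$ of $\partial M_y$ all but $CatR^2|M|$ sites are inner if they are in $V$ and outer if they are not. This is possible because these sites lie in full and thin blocks respectively.

Similarly, enlarge each $D$ to a cylinder $D'$ of radius $\rho/2+\delta\rho$ and half-height in $[2\delta\rho,3\delta\rho]$. We choose the height so that, with at most $C\delta^2\rho^2t$ exceptions, the sites within $10t$ of its top are outer, and those within $10t$ of its bottom are inner and not in extremal cells.

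Let $Y_0$ be the set of points within $10t$ of a rough site of $M_{y+t}$ or of the bottom of some $D'$. Then $|Y_0|\le CB\kappa^{-1}tR^2|M|$. Since $\sum_i|\hat\phi(\sigma_{i+1}\zeta)-\hat\phi(\sigma_i\zeta)|^2\le C(1+|\zeta|)^{-10}$, we can apply Plancherel's theorem to the currents restricted to a $2t$-neighborhood of $Y_0$. It shows that for some $i<i_0$ the scales $\sigma=\sigma_i$ and $s=\sigma_{i+1}$ satisfy
\begin{equation}\label{scale}
E\int_{Y_0}\big(|J_\sigma-J_s|+|J'_\sigma-J'_s|\big)\le C\epsilon'|Y_0|.
\end{equation}
From now on all smoothing is at scale $s$, and $r=\lambda\sigma$. None of these choices depends on the sample $\eta'$.

If $|J(z)|_1>1-c_0$, then by convexity extremal cells carry at least a third of the mass of $\phi_s(z-\cdot)$. The same holds for $J'$, so by (\ref{bulk})
\begin{equation}\label{nonext}
P(|J'(z)|_1>1-c_0)\le1/3.
\end{equation}
Moreover, $J'(z)$ is within $C/s$ of a symmetric random vector in $\PP$, to which Lemma \ref{div} applies.

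Take a grid of side $t$ with a uniformly random shift in $(2Z)^3$. Its cubes are \emph{tiles}, and the tiles that meet $M_y$ form the \emph{zone}. We label the tiles by the following rules, in which later rules overrule earlier ones. A \emph{seam} tile carries a field $F$, and a \emph{bad} tile is a seam tile with $F=0$.
\begin{itemize}
\item[(a)] A tile outside the zone is inner if it is in $V$, and outer otherwise.
\item[(b)] A tile in the zone is inner or outer if its center is. If its center is rough it is a seam tile, with $F=J+(1-\chi)J'$. Let $Y_1$ be the union of these seam tiles.
\item[(c)] Tiles in an erased cube are outer, and those within $2t$ of its boundary are bad.
\item[(d)] In a flat cube let $g=\int_{D\cap Y_1}\nu_0$. If $g\ge c_0S/100$ we change nothing. Otherwise the tiles in $D'$ become outer, and those within $3t$ of its bottom become seam tiles, with $F=\theta J+(1-\theta)J'$. Here $\theta$ is the smoothed indicator of the half-space below a plane that is parallel to the bottom and within $t$ of it. Tiles within $5t$ of the side of $D'$ are bad. So are those within $5t$ of the top that were not outer, and those within $5t$ of the bottom that were not inner.
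\item[(e)] A tile of the zone is bad if it touches a tile outside the zone with a different label, or if it is within $3t$ of $u$ or $v$.
\item[(f)] A seam or outer tile of the zone is bad if $\eta'$ has a vacant site within $3t$ of it. There is one exception. If the tile is outer, touches no tile outside the zone, and $\eta'$ is entirely vacant within $3t$ of it, we call it \emph{ruled}.
\end{itemize}
Tiles that touch and are not seam tiles have the same label. We use $\omega$ in the inner tiles, $\eta'$ in the outer tiles, and all edges parallel to the first axis in the ruled tiles. We fill the union $Y$ of the seam tiles by Lemma \ref{fill}. This is permitted by the first assertion of Lemma \ref{div}.

\subsection{The energy}

Let $I$ be the union of the inner tiles. Let $N'$ be the number of boundary edges of the new configuration that are neither within $I$ nor within the union of the outer tiles. We claim that
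\begin{equation}\label{cost}
N'\le3\int_Y|\dv F|+Ct^2\,\#\{\text{bad tiles}\}+\text{negligible terms}.
\end{equation}
By Lemma \ref{fill} we need only bound the mismatch, and the number of vacant sites just outside $Y$, on faces that do not belong to bad tiles. Between two such seam tiles $F$ is continuous.

Consider a face between a seam tile and an inner tile. The flux of $\omega$ through a square of side $r$ differs from that of $J_\sigma$ by at most $C\sigma r$ plus $C$ times the number of boundary edges within $C\sigma$ of the square. This follows from the divergence theorem, since the contributions of neighboring occupied sites cancel. When we average over the shift of the grid, the sum of these errors is at most $C\lambda^{-1}(|Y_0|/t+BR^2|M|)$. The same averaging and (\ref{scale}) allow us to replace $J_\sigma$ by $J$.

Finally $|F-J|\le C(1-\chi)$ on the face. The mean of the integral of $1-\chi$ over all these faces, and the mean number of vacant sites along them, are at most
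\begin{equation}\label{minor}
C\kappa^{3/2}|Y_0|/t\le CB\kappa^{1/2}R^2|M|.
\end{equation}
Faces of outer tiles are treated in the same way, with $|F-J'|\le C\chi+C/s$. This proves (\ref{cost}).

Let $T$ be the volume of the extremal cells of $\omega$ in erased cubes, and define the \emph{gain}
\begin{equation}
G=(1-\beta^{-1/2})\big(N(V^+)-N(I)\big)-N'+c_1T/\beta.
\end{equation}
We bound $EG$ region by region. Boundary edges outside the zone contribute a nonnegative amount. In the zone the term with $\beta^{-1/2}$ and the errors in Lemma \ref{div} are negligible, by (\ref{few}). So is the number of boundary edges within $2s$ of the faces of the grid. We may therefore replace $N$ by $\int\nu$ on any union of tiles of the zone.

\emph{Tiles of $Y_1$.} On those that keep their field, $\dv J'=0$ and $\dv F=\dv J-J'\cdot\nabla\chi$. By (\ref{d1}) they contribute at least $c_0\int\nu_0\ge0$. In particular a flat cube with $g\ge c_0S/100$ contributes at least $c_0^2S/100$.

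\emph{Erased cubes.} An erased cube of side $l$ contributes at least
\[ \min(B,\,c_1\delta^3\rho_0^3K')\,l^2-Cl^2\ge l^2. \]

\emph{Flat cubes with $g<c_0S/100$.} Let $\tilde\chi$ equal $\chi$ on $Y_1$, one on the inner tiles of (b), and zero on the outer tiles of (b). In $L^1(D)$ it is within $2\delta^3\rho^3$ of the indicator of the half-space. Hence the integral of its gradient over a suitable shorter cylinder is $-S\xi+O(\delta\rho^2)$. Its jumps, summed over all the cylinders, are bounded as in (\ref{minor}). Using (\ref{d2}) we see that, apart from negligible terms,
\begin{equation}\label{save}
\int_D\nu\ge3\int_{D\cap Y_1}|\nabla\chi|_\infty-6g\ge3|\xi|_\infty S-6g-C\delta\rho^2.
\end{equation}
All of this is gained, since $D$ now lies in outer, ruled or bad tiles.

On the seam tiles along the bottom of $D'$,
\[ \dv F=\theta\dv J+\nabla\theta\cdot(J-J'). \]
By (\ref{d1}), the first term is paid for by the boundary edges of $\omega$ in these tiles. Since $J'$ is symmetric, (\ref{nonext}) shows that wherever $|J|_1\le1-c_0$,
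\begin{equation}
E|\xi\cdot(J-J')|\le E\max(|\xi\cdot J|,|\xi\cdot J'|)+C/s\le(1-c_0/2)|\xi|_\infty.
\end{equation}
By the choice of $D'$ and averaging, we can place the plane in (d) so that the integral of $|\nabla\theta|$ over $\{|J|_1>1-c_0\}$ in these tiles is $O(\delta^2\rho^2)$. The bad tiles of (d) cost $O(\delta\rho^2)$. Thus the cost is at most $3(1-c_0/2)|\xi|_\infty S+C\delta\rho^2$. Comparing with (\ref{save}), and using $|\xi|_\infty\ge3^{-1/2}$, we see that the cube contributes at least $c_0S/2$.

\emph{The other bad tiles.} Those of (e) cost at most $CaR^2|M|$. A bad tile of (f) is either near a boundary edge of $\eta'$, or is a seam tile or a tile on the boundary of the zone around which $\eta'$ is vacant. Their mean cost is at most
\[ Ct^2e(\mu)R^3|M|+C\gamma B\kappa^{-1}R^2|M|, \]
which is negligible by (\ref{bulk}).

Each cube in (\ref{bal}) thus contributes at least $\tau_0l_i^2$, where $\tau_0>0$ does not depend on $a$. Since $a^{2/3}$ is much larger than $a$,
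\begin{equation}\label{gain}
EG\ge2\tau R^2|M|,
\end{equation}
where $\tau$ is a small multiple of $\tau_0a^{2/3}$.

If (\ref{few}) fails, let the zone consist of the tiles that meet $M_{R/3}$. Label them all outer, and apply only (a), (e) and (f). Then $EN'\le CR^2|M|$, and (\ref{gain}) holds because $B$ is large.

\subsection{Connectivity}

Let $\Pi$ be a multiple of $R$ that is about ten times the diameter of $V^+$, so that $\Pi\le CR|M|$. In a large box, repeat the construction around translates of $V$ with period $\Pi$. We use one $\eta'$, and independent samples from $P_{V,M}$.

Add to $W$ a connected \emph{frame}. It consists of the boundary of the box, a grid of lines of period $\Pi$, and in each period paths from the grid to $V$, and to $u$ and $v$ if they lie in the convex hull of $V^+$. In every seam tile that the frame meets, join it to $W$. Also join $W$, by paths of length $O(t)$, to an occupied site in each tile that touches $Y$ and has one. The number of sites added per period is negligible. We check the hypotheses of Lemma \ref{rep}.

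Let $Y'$ be a $*$-component of $Y$ that does not meet the frame. It surrounds neither $u$ nor $v$. By (K), in each component of its complement the tiles that touch $Y'$ have a single label. The links that enter $Y'$ from there belong to one system of paths with no end on the bounded side, so their number is even. Hence the number of ends in $Y'$ is even. The component of $W$ that contains the frame is then even as well.

The exterior layer of tiles of $Y'$ has an occupied site. This is clear if the layer meets the zone. Otherwise it surrounds a whole $*$-component of the zone, and hence a site of $\omega$. If the layer is inner, $\omega$ crosses it on the way to $u$. It cannot be outer, since it would then surround $V$, and $Y'$ would meet the frame.

From the occupied site that is joined to $Y'$, follow the path of $\omega$, the path of $\eta'$, or the straight line to which it belongs. Whenever this path enters a component of $Y$ from the exterior, skip to its last exit into the exterior, which is in a tile with the same label. We reach the frame, a component that meets the frame, or a component that surrounds $Y'$. By induction from the outside, all components of $Y$ are joined to the frame, and hence so are all links.

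Lemma \ref{rep} now gives a random polygon. It adds at most $C|W|$ boundary edges. This is negligible, apart from a term proportional to the surface of the box.

\subsection{The entropy}

Consider the data consisting of $\eta'$ outside the translates of $V\setminus M^+$, together with the samples from $P_{V,M}$. Since $\Phi(\mu)=0$, their entropy plus the mean logarithm of their weights is at least $\log Z(V,M)$ per period.

For each cell of $M^+$ the data contain two configurations, and the polygon retains one of them or neither. The data can be recovered from the polygon, these three-valued marks, the discarded configurations, and $O(\Pi)$ sites per period near the frame. By (\ref{loc}) and Jensen's inequality, discarding the configuration of a cell $p$ loses entropy at most the mean of
\[ f|A\cap p|+\sqrt\beta N(p)-c_1k^31_{\{p\text{ extremal}\}}+\epsilon k^3. \]
We use this for $\eta'$, and for $\omega$ in the cells that miss $I$, $u$ and $v$. For the other discarded cells we use the bound $Ck^3$. The cells that retain neither configuration meet ruled tiles or lie near $Y\cup W$. Their mean volume is at most $(C\gamma+o(1))R^3|M|$ as $\beta\to\infty$. The terms $f|A\cap p|$ cancel against the weights of the discarded sites.

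Consequently the entropy of the polygon plus the mean logarithm of its weight is, per period and in the limit of large boxes, at least
\begin{equation}\label{fin}
\log Z(V,M)+\beta EG-C(\epsilon+\gamma)R^3|M|-\beta\cdot(\text{negligible terms}).
\end{equation}
Average the law of the polygon over the translations in the box and the symmetries of the cube, and take a limit point $\mu'$ as the box grows. It is carried by regular configurations. Its mean number of vacant sites per period is at most
\[ \gamma(\Pi^3-|V|R^3)+\tfrac12\gamma|V|R^3+CR^3|M|\le\gamma\Pi^3. \]
Thus $\mu'\in\mathcal M$. By concavity and upper semicontinuity of entropy, (\ref{fin}) is at most $\Pi^3\Phi(\mu')\le0$. Since $R\le2K\beta$, (\ref{Z}) follows from (\ref{gain}).\qed

\section{Proof of Theorem \ref{t1}}

\begin{lemma}\label{all}
After decreasing $\tau$ by a constant factor, (\ref{Z}) holds for all $V$, $M$, $u$ and $v$.
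\end{lemma}

\Proof Let $(V,M)$ be a counterexample with $|V|$ minimal. Mixed blocks force $N(V^+)\ge ca^{2/3}R^2|M|$. By (\ref{crude}),
\[ Z(V,M)\le\exp\{o(R^3)|V|-ca^{2/3}\beta R^2|M|\}, \]
so $|V|\ge K''|M|$. We obtain a contradiction by verifying the other hypothesis of Lemma \ref{key}.

We first note that the nonempty configurations of a thin block have total weight at most $Ce^{-\beta/2}$. Those with $j$ boundary edges occupy at most $Cj^{3/2}$ sites. There are at most $\exp(Cj\log R+Cj^{3/2})$ of them, which is less than $e^{\beta j/2}$ if $j\le c\beta^2$. For larger $j$ we use (\ref{crude}).

Suppose that $Q\in V$ is thin, and let $\UU$ be its $*$-component among the blocks that are not full. Then $\UU\subseteq V\setminus M$. Let $U$ and $M'$ be the thin and the mixed blocks of $\UU$. Let $\Gamma$ consist of $M'$, the blocks $*$-adjacent to $M'$, and the nonempty blocks of $U$.

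The set $\Gamma$ is $*$-connected. Indeed, it contains all blocks outside $\UU$ that are $*$-adjacent to $\UU$. By (K) these form a connected set in each component of $\UU^c$. The walk can pass from one nonempty block of $\Gamma$ to another only through $\Gamma$ or through one of these components, and every block of $M'$ is nonempty or next to a nonempty block. Furthermore $\Gamma$ contains or surrounds $Q$. Hence there are at most $C^j$ choices of $(\Gamma,U,M')$ with $|\Gamma|=j$.

Let $V_i$ be the $*$-components of $V\setminus U$, and $M_i=(M\cup M')\cap V_i$. The sets $V_i^+$ are disjoint, and the restriction of the walk to $V_i^+$ is in $\Omega(V_i,M_i)$. By minimality, (\ref{Z}) holds for these pairs. What is left of each block of $U$ next to $M'$ has weight $e^{o(R^3)}$, by (\ref{crude}). Each other nonempty block of $U$ has weight at most $Ce^{-\beta/2}$. So the total weight for given $(\Gamma,U,M')$ is at most
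\begin{equation}\label{pei}
\exp\{-\tau\beta R^2|M|-\beta|\Gamma|/3\}.
\end{equation}
Since $(V,M)$ is a counterexample, $P_{V,M}(Q\text{ is thin})\le\sum_{j\ge1}C^je^{-\beta j/3}=o(1)$.

Also, by (\ref{crude}) and Jensen's inequality, the mean of $N(V^+)$ is at most $o(R^2)|V|+2\tau R^2|M|$. A block that is not thin and has vacant fraction more than $\gamma/8$ satisfies $N(Q')\ge c\gamma^{2/3}R^2$. Hence the mean proportion of such blocks is at most $o(1)+C\gamma^{-2/3}/K''$. It follows that the mean vacant fraction of $V$ is at most $\gamma/2$.\qed

In the rest of this section, and in the next, constants may depend on $\beta$.

\medskip\noindent{\bf Proof of Theorem \ref{t1} } For a walk from the origin let $\UU$ be the unbounded $*$-component of the blocks that are not full. Define $U$, $M'$ and $\Gamma$ as above. Apply Lemma \ref{all} to the $*$-components of $U^c$. As in (\ref{pei}), the walks with given $(\Gamma,U,M')$ and given endpoint have weight at most $e^{-\beta|\Gamma|/3}$. There are at most $C|\Gamma|^3$ endpoints. Therefore, summing over walks of all lengths $|\omega|$,
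\begin{equation}\label{top}
\sum_{\omega:\,|\Gamma|\ge j}e^{-f|\omega|-\beta H(\omega)}\le Ce^{-j}.
\end{equation}
Let $\mathcal A=\Gamma\cup U^c$. This set contains the walk, and its blocks that are adjacent to its complement belong to $\Gamma$. Hence $|\omega|\le R^3|\mathcal A|\le C|\Gamma|^{3/2}$, and (\ref{top}) gives the upper bound in (\ref{main}).

Let $p_m$ be the sum of $e^{-fm-\beta H}$ over polygons with $m$ sites, up to translation. By the upper bound, $p_m\le C$. Let $q_m$ be the weight of the regular configurations with $m$ occupied sites in a cube of side $l$. Lemma \ref{rep}, with $W$ the boundary of the cube, gives
\[ q_m\le e^{Cl^2}\max_{|m'-m|\le Cl^2}p_{m'}\le e^{C'l^2}. \]
On the other hand, $\Phi(\mu)=0$ implies that $E_\mu\log q_m\ge-\log(l^3+1)$, where $m$ is the random number of occupied sites. Since $\mu(m\ge l^3/2)\ge1/2$, for each large $l$ there is an $m'\in[l^3/3,2l^3]$ with $p_{m'}\ge e^{-Cl^2}$.

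We now use the usual concatenation; see \cite[Section 3.2]{MS}. The lexicographically last site of a walk is an end, or has a link perpendicular to the first axis. Place a suitably rotated polygon immediately beyond it, and either attach the opened polygon to the end or flip a switch. The energy is at most the sum of the two energies, and the map has bounded multiplicity. Thus $Z_{n+m}\ge ce^{fm}p_mZ_n$. Deleting the last site gives
\begin{equation}\label{del}
Z_{n-1}\ge cZ_n.
\end{equation}
Any integer is a sum of the numbers $m'$ found above, with geometrically decreasing remainders, and a bounded term. Consequently
\begin{equation}\label{add}
Z_{n+m}\ge e^{fm-Cm^{2/3}}Z_n,\qquad n,m\ge1.
\end{equation}
Taking $n=1$ completes the proof.\qed

\section{Proof of Theorem \ref{t2}}

By (\ref{top}) and Theorem \ref{t1} we may assume that $|\Gamma|\le Cn^{2/3}$, and so $|\mathcal A|\le Cn$. This still allows long thin arms. We cut them off, and restore their length with (\ref{add}).

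We measure lengths in blocks. Let $\vartheta$ be small, $b=C_1n^{1/3}$ and $d=C_2b$, where $C_1$ and $C_2$ are large in terms of $\vartheta$. Suppose that $\Gamma$ has sup-diameter at least $d$.

We construct a family of cubes of blocks, starting with the block of the origin. Let $X$ be their union and $j$ their number, and set $m=|\mathcal A\setminus X|$ and $g=|\Gamma\setminus X|$. The \emph{shell} of a cube consists of the three layers of blocks around it. As long as possible, perform the first of the following steps that applies.
\begin{enumerate}
\item If two cubes are within distance $10$, replace them by a smallest cube that contains both.
\item If a shell contains more than $\vartheta m^{2/3}/j$ blocks of $\mathcal A$, add it to its cube.
\item If a shell contains more than $(\vartheta g/b)^2$ blocks of $\Gamma$, add it to its cube.
\item If a cube of side $\lceil2m^{1/3}\rceil$ contains more than $\vartheta^3m$ blocks of $\mathcal A\setminus X$, add it to the family.
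\end{enumerate}

The sum of the sides never exceeds $b$. To see this, note that Step 4 reduces $m$ geometrically. Hence $j\le1+\vartheta^{-3}\log(|\mathcal A|/m)$, and Steps 1 and 4 contribute at most $C(\vartheta)n^{1/3}$. Step 2 reduces $m^{1/3}$ by at least $\vartheta/(3j)$, so it occurs at most $C(\vartheta)n^{1/3}$ times. While the sum of the sides is at most $b$ we have $g\ge d/2$, because $\Gamma$ is $*$-connected. Considering dyadic ranges of $g$, we see that Step 3 occurs at most $C\log n+Cb^2/(\vartheta^2d)\le b/20$ times.

When the procedure stops, apply the isoperimetric inequality in a grid of cubes of side $\lceil2m^{1/3}\rceil$. Since Step 4 does not apply, $\mathcal A\setminus X$ has at least $cm^{2/3}/\vartheta$ boundary faces. It has at most $6g+6\vartheta m^{2/3}$ of them. Therefore
\begin{equation}\label{small}
m^{2/3}\le C\vartheta g.
\end{equation}

Consider the first layer of blocks around a cube of side $l$. Every component of $\mathcal A$ in this layer is the whole layer or contains a block of $\Gamma$. Any $i$ blocks of the layer can be joined within it, to each other and to the corners, by $Cl\sqrt{1+i}$ blocks; use a grid of spacing $l/\sqrt{1+i}$. Hence each first layer has a connected subset that contains its corners and all its blocks of $\mathcal A$. The union $\Sigma$ of these subsets satisfies
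\[ |\Sigma|\le\vartheta m^{2/3}+C(b+\vartheta g)\le C\vartheta g. \]

Cut the walk along the boundary of $X$. We apply Lemma \ref{rep} twice, with $W$ consisting of the sites along this boundary that are next to $\Sigma$, and the ends of the walk. If the result is a polygon we open it.

First translate the cubes, with their contents, into a row, and connect the corners of consecutive cubes. This gives a walk with $n'$ sites, where $-C|\Sigma|\le n-n'\le R^3m+C|\Sigma|$. By (\ref{del}), (\ref{add}) and (\ref{small}), the total weight of such walks is at most $e^{C\vartheta g}Z_ne^{-fn}$.

Next delete the contents of the cubes and reconnect what is outside, ignoring any cube that was not visited. For the resulting walk no block in or next to $X$ is full, and the other blocks keep their types. Thus its set $\Gamma$ contains all blocks of the original $\Gamma$ that are outside the cubes and their shells. By (\ref{top}) the total weight of such walks is at most $Ce^{-g/2}$.

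There are at most $\exp(C(\vartheta)\log^2n)$ choices for the cubes, for $n'$ and for the positions of the two walks. The choice of $\Sigma$, the configuration that was changed, and the change in weight account for a factor $C^{|\Sigma|}$. Hence the probability in question is at most
\[ \sum_{g\ge d/2}\exp\{C(\vartheta)\log^2n+C\vartheta g-g/2\}\le\tfrac12e^{-n^{1/3}}, \]
if $\vartheta$ is small and $n$ is large.\qed

\section{Proofs of Lemmas \ref{ent}--\ref{fill}}

\noindent{\bf Proof of Lemma \ref{ent} } Divide $Z^3$ into tubes with $2\times2$ cross section, and let two paths run up each tube. If they enter a layer at adjacent sites, there are three ways for them to cover it and leave at adjacent sites. Hence $h_*\ge\frac14\log3>0.27$.

We count the regular, fully occupied, extremal configurations on $p$. After reflections, all but $c_0k^3+O(k^2)$ links go from an even site $x$ to one of the sites $x+e_i$. Specify the sites that are on the boundary of $p$ or have another kind of link, together with their links. For small $c_0$ and large $k$ this can be done in $e^{0.01k^3}$ ways.

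Every remaining site lacks exactly one of its three edges of the form $\{x,x+e_i\}$, $x$ even. Suppose that $e_1$ is the direction lacked most often by even sites. Reveal the even sites in order of decreasing $x_1$. When we reach $x$, the other two such edges at $x+e_1$ are known, so we know whether $x$ lacks $e_1$. If it does not there are two choices, and this happens at most $k^3/3$ times. Since $\frac13\log2<0.232$, there are at most $e^{0.25k^3}$ configurations in all.

Take $c_1=0.02$. In (\ref{loc}) the fully occupied configurations contribute $e^{o(k^3)}$ and the empty one contributes $1$. The rest contribute at most $C^{k^3}e^{-\sqrt\beta}$.\qed

\noindent{\bf Proof of Lemma \ref{div} } We have $\dv J(z)=2\sum_{x\in A}\pi(x)\phi_s(z-x)$. This is $O(1/s)$, so the even sites contribute $\chi/2+O(1/s)$ to $\chi$. The directions of the links at an even site add up to a vector in $2\PP$. This gives the first assertion.

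Let $p_v\ge0$ be numbers, indexed by the six unit vectors $v$, with sum $2$. Set $J(p)=\frac12\sum p_vv$, and $p_e=p_v$ for the edge $e=\{x,x+v\}$ with $x$ even. Then
\begin{equation}\label{id}
\dv J-J(p)\cdot\nabla\chi=\sum_e\pi(x_e)p_e\phi_s(z-x_e)+O(s^{-4}N(Q)),
\end{equation}
where the sum is over the boundary edges.

To see this, write $2=\sum_{e\ni x}p_e$ in the formula for $\dv J$. The boundary edges give the sum in (\ref{id}). An edge $\{x,x+v\}$ within $A$ gives $p_vv\cdot\nabla\phi_s(z-x)+O(s^{-5})$. Pairing even and odd sites, we see that these terms add up to $J(p)\cdot\nabla\chi$, with error $O(s^{-4}N(Q)+s^{-5}|A\cap Q|)$. Replacing $A$ by its complement changes the signs of the three main terms, within the stated error. So we may assume that $A$ is the minority in $Q$, in which case $|A\cap Q|\le CsN(Q)$. This proves (\ref{id}).

Taking $p_v=1/3$ gives $\dv J=(\nu_+-\nu_-)/3$, up to the error. Taking $p$ concentrated on one $v$ then gives (\ref{d2}).

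Finally take $p_v=2(J'\cdot v)^++(1-|J'|_1)/3$. Then $J(p)=J'$, and $Ep_v=1/3$ by symmetry. Write the sum in (\ref{id}) as $b_+-b_-$, according to the sign of $\pi(x_e)$. We have
\[ |b_+-b_-|=b_++b_--2\min(b_+,b_-),\qquad E(b_++b_-)=\nu/3. \]
With probability at least $1/2$ all the $p_v$ are at least $c_0/3$, and then $\min(b_+,b_-)\ge c_0\nu_0/3$. This gives (\ref{d1}).\qed

For Lemma \ref{fill} we need two constructions. Call one axis vertical. A \emph{pattern} is the set of vertical links that cross a horizontal plane. Say that a column holds a \emph{particle} if it has a link and the site below the plane is even, or if it has no link and this site is odd. The flux through a square of even side is the number of particles minus half the area.

A \emph{stage} is a stack of an even number, at least eight, of horizontal layers. Tile the plane by parallel dominoes placed side by side in strips of width two. Over each domino do the following.
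\begin{itemize}
\item If one link enters from below, continue it by a zigzag that uses the horizontal edge in every layer.
\item Otherwise use two vertical lines. Join them at the bottom if no link enters. At the top either join them or continue both, as we please.
\end{itemize}
All sites get two links. In the second case the domino holds exactly one particle, and our choice is whether to move it to the other column. Thus a stage performs any set of exchanges along its dominoes.

The two lines over a domino are related by a switch. So are the pieces over neighboring dominoes of a strip: use two horizontal links if both are zigzags, and two vertical links otherwise. Placing these switches at alternating heights in the first six layers makes them disjoint. Hence \emph{everything over a strip is connected through links and switches}.

\begin{lemma}\label{slab}
Consider a slab of even thickness at least $Cr$ whose base is a square tiled by squares of even side $r$. Prescribe patterns on its bottom and top. The slab can be filled so that, over a square where the two fluxes differ by $\Delta_0$, there are at most $|\Delta_0|/2+C$ vacant sites. There is a connected set that contains all ends, and consists of the side walls and $Cr$ sites per square. All links are joined to it through links and switches.
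\end{lemma}

\Proof Any permutation of an $r\times r$ grid is a product of $3r$ rounds of disjoint exchanges of neighbors, \cite{ACG}. Each round takes four stages. So in $O(r)$ stages we can pack the particles of each square into its $2\times2$ subsquares, in a fixed order. Do this from the bottom and from the top, and leave two layers in the middle. We truncate the stages at the side walls.

With at most two exceptions per square, a subsquare now holds zero or four particles on each side of the middle layers. If the numbers agree, use two zigzags. If they differ, the links from below enter at two opposite corners, and those from above at the other two corners. In each of the two layers, join the entering links through a third corner and leave the fourth vacant. This absorbs four units of flux with two vacant sites. Leave the exceptional subsquares vacant, and connect them to the walls by a grid of lines of spacing $r$. Every strip reaches the walls.\qed

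A configuration in a cube has \emph{face fluxes} $a_i^\pm$, $i=1,2,3$, with precision $\epsilon''$, if the following holds. On the two faces perpendicular to $e_i$, the flux per unit area in the direction $e_i$ is within $\epsilon''$ of $a_i^+$, respectively $a_i^-$, in every rectangle whose sides exceed a constant that does not depend on the size of the cube.

\begin{lemma}\label{cube}
For each $\delta'>0$ there is a $\delta''>0$ with the following property. Suppose that $J\in(1-\delta')\PP$, $|a_i^\pm-J_i|\le\delta''$ and $\sum_i(a_i^+-a_i^-)=0$. For any precision, every sufficiently large cube of even side has a regular, fully occupied configuration with these face fluxes.
\end{lemma}

\Proof First consider constant fluxes $J\in\partial\PP$. By symmetry there are two cases.

If $J_i\ge0$ and $\sum J_i=1$, choose an index $i$ for each even value of $x_1+x_2+x_3$, and link each $x$ with this value to $x+e_j$ for both $j\ne i$. Use the index $i$ with frequency $1-2J_i$.

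If $J_1=1/2$, link each even $x$ to $x+e_1$ and to $x+v$, where $v\in\{\pm e_2,\pm e_3\}$ depends only on $x_1$ and has mean $(0,2J_2,2J_3)$.

In both cases the configuration is regular and fully occupied. We approximate the frequencies by periodic sequences.

Next we show how to stretch a configuration in a box with even sides. Cut it along a horizontal plane and insert a \emph{package}: three stages without exchanges, separated by two single layers. In a single layer we use any perfect matching, some of whose edges may leave the box. Each site then needs one vertical link, so the pattern is replaced by its complement. After the two single layers it is restored.

Any new cycle meets a stage. Flip switches as long as this merges a cycle with another component. A remaining cycle contains everything over a strip, so it has a link in a side face of the box. Replace this link by the two outward links at its endpoints. These carry no net flux, and the configuration is regular again.

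A matching inside the box sends no flux through the sides. If the cross section is a square we can also match each even site $x$ of the layer in the direction $e_1$ on one side of the diagonal $x_1=x_2$, and in the direction $-e_2$ on the other. This carries flux $1/2$ per unit length in through one side and out through an adjacent side. The same can be done for any two adjacent sides, with either sign.

Now insert packages at equally spaced planes, so that they form a fraction $1-\theta$ of the new box, and let the matchings vary periodically. The fluxes on the top and bottom do not change. The vector $a$ of the four side fluxes becomes $\theta a+(1-\theta)b$. Here $b=0$ is always possible. If the cross section is a square, $b$ can be any sufficiently small vector with zero net outflow.

Start from a cube with constant flux $J^0$. Stretch it in the direction $e_3$ with a vector $b$, then in the direction $e_2$ with the vector $0$, and then in the direction $e_1$ with a vector $b'$. The first and third cross sections are squares. We get a cube with face fluxes
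\begin{equation}
\theta^2J^0+\theta(1-\theta)b+(1-\theta)b'.
\end{equation}
With $b=b'=0$ this gives all constant fluxes in $\PP$. Now repeat the procedure with $\theta^2=1-\delta'$. Every small perturbation with zero net outflow is the sum of one on the faces perpendicular to $e_1,e_2$ and one on the faces perpendicular to $e_2,e_3$, each with zero net outflow. This gives the required fluxes. For a given precision finitely many constructions suffice, so the result is uniform in the data.\qed

\noindent{\bf Proof of Lemma \ref{fill} } Let $\delta'$ be a small multiple of $\epsilon'$, and replace $F$ by $(1-2\delta')F$. This increases the mismatch by at most $C\delta'|Y|/t$. Divide $Y$ into small cubes of side $m=\lambda r$. In each, take the mean normal components of $F$ on the six faces, and change one of them so that the net outflow is zero. The total flux changed in this way is at most $\int_Y|\dv F|$. Since $F$ varies by $O(1/\lambda)$ in a small cube, Lemma \ref{cube} applies to these numbers.

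Realize them in a slightly smaller concentric cube. Leave a margin $Cr$ if the small cube touches $\partial Y$, and a margin of order $\sqrt m$ otherwise. Use Lemma \ref{slab} to fill the gaps between facing sides, and those next to $\partial Y$, with squares of side $r$ or of order $\sqrt m$ accordingly. The remaining space, along the edges of the small cubes, is left vacant apart from the ends of links that enter it. Put its boundary in $W$, together with the sets from Lemma \ref{slab} and a bounded number of sites at each corner to make the connections.

There are $O(|Y|/(tm^2))$ small cubes that touch $\partial Y$. Each contributes $O(m^2/\lambda+m^2/r)$ to $|W|$ and to the error in the fluxes, besides the error in Lemma \ref{cube}. That error is $o(m^2)$ per small cube as $r\to\infty$, and so is the contribution of each other small cube to $|W|$. Since $t/m$ is fixed, all these terms add up to at most $(C/\lambda+o(1))|Y|/t$. Apart from them, the slabs have at most $\frac12(\int_Y|\dv F|+\Delta)$ vacant sites. Each of these has six edges.\qed

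\section{Appendix: Reconnecting paths}

We prove Lemma \ref{rep}. We use the classical splitting property of a connected multigraph with even degrees. At a vertex of degree at least four, each half-edge has at most one \emph{mate}, that is, another half-edge such that joining the two and detaching them from the vertex disconnects the graph. Indeed, if all half-edges are detached from the vertex, each component holds an even number of them. Two are mates only if they are alone in their component.

Join components of $W$ that are within a large constant distance of each other. If two odd components remain, connect them by a fictitious edge. Contract each component of $W$ to a vertex. The links then form a multigraph with even degrees. As long as it is disconnected, some switch has its two links in different components, and we flip it. This merges the two components, since an even multigraph has no bridge. We may therefore assume that the multigraph is connected.

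We treat the components of $W$ one at a time. Delete the links that meet the component, and regard all the ends near it as one vertex. Deleting further nearby links, extending a path into a vacant site, and joining two ends that are not mates all preserve connectivity.

Fix large integers $h$ and then $L$, with $L$ even. Let $S_j$ be the set of sites with
\[ |x_1|+|x_2|+(|x_3|-h)^+=j, \]
and let $\Lambda=\bigcup_{j\le L}S_j$. We claim that by these operations in $\Lambda$ we can remove all ends in $\Lambda$ except at most two, and leave those next to its center. The lemma follows by moving the center along a tour of the component. At the last step we join the two remaining ends, or keep the single one. If no links are left at all, we put down a square.

To prove the claim, delete all links that meet $\Lambda\setminus S_L$. The ends in $\Lambda$ now lie on $S_L$. We move them inward by the following device. Some sites are assigned one target, and these targets are distinct. The others are assigned two targets, and these pairs are disjoint. Move the ends of the first kind. An end of the second kind then moves to a vacant target, if it has one. Otherwise it is joined to the end on one of its two targets, at least one of which is not its mate.

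For example, a diagonal row of $j\ge3$ sites can be moved onto the parallel row of $j-1$ sites that lie between them. Assign two targets to one site in the middle, and move the others towards it.

Consider the cap $x_3\ge h$, which is half of an octahedron. We move its ends from $S_q$ to $S_{q-1}$ for $q=L,\ldots,7$. Each of the eight ridges is a diagonal row, and the vertices have one target each. In an open face let $(j,i)$ be the site of $S_q$ with $|x_1|=i$ and $|x_1|+|x_2|=j+1$. Let $[j,i]$ be the site of $S_{q-1}$ with $|x_1|=i$ and $|x_1|+|x_2|=j$. Then $(j,i)$ is adjacent to $[j,i-1]$, $[j,i]$ and $[j+1,i]$. The rows $j\ge6$ are moved as above. For the first five rows the single targets are
\[\begin{array}{llll}
(1,1)\to[2,1],&(2,2)\to[3,2],&(3,1)\to[3,1],&(3,2)\to[4,2],\\
(4,1)\to[4,1],&(4,3)\to[5,3],&(4,4)\to[4,3],&(5,1)\to[5,1],\\
(5,3)\to[5,2],&(5,5)\to[5,4],
\end{array}\]
and the pairs are
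\[\begin{array}{lll}
(2,1)\to[2,1],[3,1];&(3,3)\to[3,2],[4,3];&(4,2)\to[4,1],[4,2];\\
(5,2)\to[5,1],[5,2];&(5,4)\to[5,3],[5,4].
\end{array}\]
The ends that reach $S_6$ lie in distinct columns, and we extend them straight down. The other cap is treated in the same way.

In each plane $|x_3|<h$, divide $S_L$ into eight diagonal rows of $L/2$ sites, and shrink each row to two sites. This does not use the region $|x_1|+|x_2|\le L/2$, $|x_3|<h$. We are left with $O(h)$ ends, each with its own entrance to this vacant region. Since $h$ is large and $L$ is much larger, we can lead them by disjoint paths to vertical lines that are far apart. Three horizontal planes then suffice to connect these lines in any pairing, and to lead any two of them to the center. We choose the pairs successively, avoiding mates, until at most two ends remain. This proves the claim.\qed

\end{document}
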